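\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Ce}{{\mathbb C}}
\renewcommand{\Re}{{\mathbb R}}
\newcommand{\Qe}{{\mathbb Q}}
\newcommand{\Ze}{{\mathbb Z}}
\newcommand{\Te}{{\mathbb T}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Groups with isomorphic $C^*$-algebras]
{Torsion-free solvable groups with isomorphic $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 46L35, 22D25; Secondary 46L55, 20F16}

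\begin{abstract}
We construct continuum many pairwise nonisomorphic, finitely generated, torsion-free solvable groups whose group $C^*$-algebras are all isomorphic. Thus torsion-free amenable groups need not be $C^*$-superrigid. This follows from a classification, up to isomorphism and up to strong Morita equivalence, of the twisted group $C^*$-algebras of a class of affine groups in terms of those of their linear parts. In the metabelian case the latter are noncommutative tori.
\end{abstract}

\maketitle

\section{Introduction} \label{intro:sec}

Let $G$ be a countable amenable group and let $\sigma$ be a $2$-cocycle on $G$ with values in the circle $\Te$. The twisted group $C^*$-algebra $C^*(G;\sigma)$ is generated universally by unitaries $u_g$ satisfying
\[
u_gu_h=\sigma(g,h)u_{gh}.
\]
For $\sigma=1$ this is the group algebra $C^*(G)$. For $G=\Ze^n$ and $\sigma_\theta(g,h)=e^{\pi i g\theta h^t}$, with $\theta$ real and skew-symmetric, it is the noncommutative torus $A_\theta$.

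How much of the pair $(G,\sigma)$ does the algebra remember? For abelian groups the answer is given by $K$-theory. Building on Phillips's work on simple noncommutative tori \cite{Phillips}, Elliott and Li proved that the ordered $K_0$-group and the center classify the twisted group $C^*$-algebras of finitely generated abelian groups up to strong Morita equivalence \cite[Theorem 1.1]{EL}. Much of the information in the cocycle is lost.

When there is neither a cocycle nor torsion, the evidence has pointed the other way. A group is called {\it $C^*$-superrigid} if its reduced $C^*$-algebra determines it up to isomorphism. Torsion-free abelian groups have this property \cite{Scheinberg}. Eckhardt and Raum extended this to finitely generated torsion-free $2$-step nilpotent groups, by viewing their $C^*$-algebras as fields of noncommutative tori and computing traces on $K_0$ \cite{ER}. Free nilpotent groups \cite{Omland} and certain amalgamated free products \cite{CI} are also $C^*$-superrigid. It has long been asked whether every torsion-free group is (see the introduction of \cite{ER}). We answer this question in the negative.

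\begin{theorem} \label{main:thm}
(1) There are continuum many pairwise nonisomorphic, finitely generated, torsion-free solvable groups whose $C^*$-algebras are all isomorphic.

(2) Let $K$ be a finitely generated field of characteristic $0$, and let $L$ be a torsion-free subgroup of finite index in $K^\times$. The isomorphism class of $C^*(K\rtimes L)$ depends on neither $K$ nor $L$, whereas the metabelian group $K\rtimes L$ determines the pair $(K,L)$ up to isomorphism.
\end{theorem}

For example, attach a sign to each prime number, and let $L\subseteq\Qe^\times$ be generated by the signed primes. The maps $x\mapsto ax+b$ with $a\in L$ and $b\in\Qe$ form a torsion-free group. Different choices of signs give nonisomorphic groups, and all choices give the same $C^*$-algebra. We are not aware of any earlier pair of nonisomorphic torsion-free amenable groups with isomorphic $C^*$-algebras.

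Theorem~\ref{main:thm} comes from a classification of twisted group algebras. Let $V$ be a nonzero countable vector space over $\Qe$. We call a countable torsion-free amenable subgroup $L$ of $\GL(V)$ {\it admissible} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] The group $S=L\cap\Qe^\times$ of scalars in $L$ has finite index in $\Qe^\times$.
\item[(A2)] For every finite set $F\subseteq V\setminus\{0\}$, every finite-dimensional subspace $V_0$ and every $\eps>0$, there is a finitely supported probability measure $p$ on $L$ such that
\[
p(\{g\in L: gv\in W\})<\eps
\]
for all $v\in F$ and all subspaces $W$ not containing $V_0$.
\end{enumerate}
Condition (A2) is a quantitative form of irreducibility.

\begin{theorem} \label{class:thm}
For $j=1,2$, let $L_j\subseteq\GL(V_j)$ be admissible and let $\sigma_j$ be a $2$-cocycle on $G_j=V_j\rtimes L_j$. Let $A_j=C^*(L_j;\sigma_j|_{L_j})$, and let $\omega_j:K_0(A_j)\to\Re$ be induced by the canonical trace.
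\begin{enumerate}
\item $C^*(G_1;\sigma_1)$ and $C^*(G_2;\sigma_2)$ are isomorphic if and only if some isomorphism from $A_1$ onto $A_2$ carries $\omega_1$ to $\omega_2$.
\item They are strongly Morita equivalent if and only if some strong Morita equivalence between $A_1$ and $A_2$ carries $\omega_1$ to a positive multiple of $\omega_2$.
\end{enumerate}
\end{theorem}

In particular $C^*(V\rtimes L)$ depends only on the abstract group $L$, and not on $V$ or on the action. When $L$ is abelian, the classification reduces to that of noncommutative tori.

\begin{corollary} \label{tori:coro}
For $j=1,2$, let $G_j=K_j\rtimes L_j$ be as in Theorem~\ref{main:thm}(2), and let $\sigma_j$ be a $2$-cocycle on $G_j$. The algebras $C^*(G_j;\sigma_j)$ are isomorphic (resp.~strongly Morita equivalent) if and only if the infinite-dimensional noncommutative tori $C^*(L_j;\sigma_j|_{L_j})$ are.

If $\sigma_j$ is the pull-back of $\sigma_{\theta_j}$ under a surjection $G_j\to\Ze^{n_j}$, then the algebras $C^*(G_j;\sigma_j)$ are strongly Morita equivalent if and only if the simple quotients of $A_{\theta_1}$ and $A_{\theta_2}$ have isomorphic ordered $K_0$-groups.
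\end{corollary}

The proof of Theorem~\ref{class:thm} has two parts. First, the kernel of the quotient map $C^*(V\rtimes L;\sigma)\to C^*(L;\sigma)$ is always the Razak--Jacelon algebra $\cW$. This uses the classification theorem of Elliott, Gong, Lin, and Niu \cite{EGLN}. Most of our work goes into verifying its hypothesis of $\cZ$-stability, for an action on a space which is not compact and may be infinite-dimensional. Second, the extension is determined by the trace on $K_0$. Here we follow the theory of extensions by $\cW$ due to Lin and Ng \cite{LN} and to Gabe, Lin, and Ng \cite{GLN}.

Section~\ref{prelim:sec} fixes notation and states the classification results that we quote. In Section~\ref{comp:sec} we prove a comparison property for the action of $L$ on the dual of $V$. Theorem~\ref{class:thm} is proved in Section~\ref{class:sec}. Section~\ref{groups:sec} constructs the groups and derives Theorem~\ref{main:thm} and Corollary~\ref{tori:coro}.

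\section{Preliminaries} \label{prelim:sec}

\subsection{Twisted group algebras of affine groups} \label{affine:subsec}

Until the end of Section~\ref{class:sec}, $L\subseteq\GL(V)$ is admissible, $G=V\rtimes L$, and $S=L\cap\Qe^\times$. Note that $S$ is central in $L$.

\begin{lemma} \label{homology:lemma}
We have $H_i(L;\bigwedge^kV)=0$ for all $i\ge0$ and $k\ge1$. Every $2$-cocycle on $G$ is cohomologous to the pull-back of its restriction to $L$.
\end{lemma}
\begin{proof}
Choose an integer $m>1$ in $S$. It acts on $\bigwedge^kV$ as multiplication by $m^k$. Being central, it acts as the identity on $H_i(L;\bigwedge^kV)$. So this rational vector space is annihilated by $m^k-1$, and is zero. Since $H_k(V;\Ze)=\bigwedge^kV$, the Hochschild--Serre spectral sequence shows that $G\to L$ induces an isomorphism on $H_2(\,\cdot\,;\Ze)$. It therefore does so on $H^2(\,\cdot\,;\Te)={\rm Hom}(H_2(\,\cdot\,;\Ze),\Te)$.
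\end{proof}

Accordingly we take $\sigma$ to be pulled back from a normalized cocycle on $L$. The group $L$ acts on the compact dual group $\hat V$ by $(g\chi)(v)=\chi(g^{-1}v)$, and $C^*(G;\sigma)=C(\hat V)\rtimes_\sigma L$. Let $\mu$ be the Haar probability measure on $\hat V$, and put
\[
X=\hat V\setminus\{1\},\qquad I=C_0(X)\rtimes_\sigma L .
\]
Evaluation at the trivial character gives an extension
\begin{equation} \label{ext:eq}
0\longrightarrow I\longrightarrow C^*(G;\sigma)\longrightarrow C^*(L;\sigma)\longrightarrow0,
\end{equation}
which is split by the inclusion of $L$ in $G$. Let $\Phi$ be the canonical faithful conditional expectation onto $C(\hat V)$. The canonical trace of $C^*(G;\sigma)$ is $\tau=\mu\circ\Phi$. Since $\mu(X)=1$, its restriction to $I$ is a state. As $\tau$ is faithful, the ideal $I$ is essential.

\subsection{The Razak--Jacelon algebra} \label{W:subsec}

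We write $\cZ$ for the Jiang--Su algebra, $\cW$ for the Razak--Jacelon algebra \cite{Jacelon}, and $\precsim$ for Cuntz subequivalence. UCT stands for the universal coefficient theorem of \cite{RS}. We shall use four known theorems.

\begin{theorem}[\cite{EGLN}, \cite{CE}] \label{W:thm}
Let $B$ be a separable, simple, nuclear, $\cZ$-stable $C^*$-algebra satisfying the UCT, with $K_0(B)=K_1(B)=0$. Suppose that $B$ has a tracial state, and that every densely defined lower semicontinuous trace on $B$ is a multiple of it. Then $B\cong\cW$.
\end{theorem}

The next criterion is due to Hirshberg and Orovitz \cite{HO} in the unital case. Its nonunital form was introduced in \cite{AGJP, CLS} and proved in \cite{CLS}.

\begin{theorem} \label{tracial:thm}
Let $B\not\cong\Ce$ be a separable simple nuclear $C^*$-algebra. Suppose that for all $n\ge1$, $\eps>0$, finite $\cF\subseteq B$, and nonzero positive contractions $x,a\in B$, there is a completely positive contractive order zero map $\varphi:M_n\to B$ such that
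\[
(x(1-\varphi(1))x-\eps)_+\precsim a,\qquad \|[\varphi(z),b]\|<\eps
\]
for all contractions $z\in M_n$ and all $b\in\cF$. Then $B$ is $\cZ$-stable.
\end{theorem}

\begin{theorem}[\cite{Lin}, \cite{LN}] \label{corona:thm}
The corona algebra $M(\cW)/\cW$ is simple and purely infinite. The extension of the tracial state of $\cW$ to $M(\cW)$ induces an isomorphism $K_0(M(\cW))\cong\Re$, and $K_1(M(\cW))=0$.
\end{theorem}

\begin{theorem}[Kirchberg; see \cite{Gabe}] \label{Kirchberg:thm}
Let $A$ be unital, separable and nuclear, and let $D$ be unital, simple and purely infinite. Two unital injective $*$-homomorphisms $A\to D$ with the same class in $KK(A,D)$ are asymptotically unitarily equivalent.
\end{theorem}

\section{Comparison} \label{comp:sec}

For a compact set $C\subseteq X$ and an open set $U\subseteq X$, write $C\prec U$ if there are open sets $O_1,\dots,O_n$ covering $C$ and elements $g_1,\dots,g_n\in L$ such that the sets $g_iO_i$ are pairwise disjoint subsets of $U$. Our goal in this section is the following.

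\begin{proposition} \label{comp:prop}
For every nonempty open set $U\subseteq X$ there is $\delta>0$ such that $C\prec U$ for every compact set $C\subseteq X$ with $\mu(C)<\delta$.
\end{proposition}

\begin{remark}
Comparison is well developed for actions on compact spaces; see \cite{Kerr} and the recent work \cite{GL}. We borrow three ideas from that theory: augmenting paths in groups of slow growth \cite{DZ}, sets with thin boundary \cite{KS}, and the use of a normal subgroup to obtain comparison for the whole group \cite{Naryshkin}. Since $X$ is not compact and $\hat V$ has a fixed point, we give a direct proof.
\end{remark}

We begin with equidistribution. For $\chi\in X$, let
\[
W_\chi=\{v\in V:\chi(\Qe v)=\{1\}\}.
\]
This is a proper subspace of $V$. Fix a F\o lner sequence $(J_k)$ for the additive group $\Qe$, with $0\notin J_k$. For $q_0\in\Qe$, $w\in V$ and $\chi\in\hat V$ we have
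\begin{equation} \label{Folner:eq}
|1-\chi(q_0w)|\cdot\Big|\frac1{|J_k|}\sum_{q\in J_k}\chi(qw)\Big|\le\frac{|J_k\,\triangle\,(J_k+q_0)|}{|J_k|}.
\end{equation}
So if $w\notin W_\chi$, the average in (\ref{Folner:eq}) tends to $0$, uniformly on a neighborhood of $\chi$.

\begin{lemma} \label{equi:lemma}
Let $C\subseteq X$ be compact, $f\in C(\hat V)$, and $\eps>0$. There is a finitely supported probability measure $p$ on the group $\Qe^\times L$ such that
\[
\Big|\sum_gp(g)f(g\chi)-\int f\,d\mu\Big|<\eps\qquad\mbox{for all }\chi\in C.
\]
\end{lemma}
\begin{proof}
Trigonometric polynomials are dense in $C(\hat V)$. So it suffices, given a finite set $F\subseteq V\setminus\{0\}$, to find $p$ with $|\sum_gp(g)\chi(g^{-1}v)|<2\eps$ for all $v\in F$ and $\chi\in C$. By compactness there is a finite-dimensional subspace $V_0$ on which every $\chi\in C$ is nontrivial, so that $V_0\not\subseteq W_\chi$. Let $p_0$ be given by (A2) for $F$, $V_0$ and $\eps$. By (\ref{Folner:eq}), each $\chi\in C$ has a neighborhood such that
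\[
\Big|\sum_hp_0(h)\frac1{|J_k|}\sum_{q\in J_k}\chi'(qhv)\Big|<2\eps
\]
for all $\chi'$ in this neighborhood, all $v\in F$, and all large $k$. By compactness one $k$ serves for all of $C$. Let $p$ be the distribution of $(qh)^{-1}$, where $q$ is uniform on $J_k$ and $h$ has distribution $p_0$.
\end{proof}

If $W$ is a proper subspace of $V$, then $S$ has infinite orbits on the nonzero elements of $V/W$. Hence $S$ acts ergodically on the annihilator $W^\perp$ with its Haar measure. In particular $S$ acts ergodically on $(X,\mu)$.

\begin{lemma} \label{dyn:lemma}
\begin{enumerate}
\item For every nonempty open $U\subseteq X$ there is $c\in(0,1]$ with the following property. For every compact $C\subseteq X$ there is a finitely supported probability measure $p$ on $L$ such that $\sum_gp(g)1_U(g\chi)\ge c$ for all $\chi\in C$. In particular $L$ acts minimally on $X$.
\item Every $L$-invariant Radon measure on $X$ is a multiple of $\mu$.
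\item The fixed point set of each $g\in L\setminus\{1\}$ is $\mu$-null.
\item $S$ acts freely on $X$. If $O\subseteq X$ is open and $\chi\in O$, then $S\chi\cap O$ is infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q_1,\dots,q_m$ represent the cosets of $S$ in $\Qe^\times$. They also represent the cosets of $L$ in $\Qe^\times L$.

(1) By ergodicity of $S$, we can choose $r_j\in q_j^{-1}S$ one after another so that $U'=\bigcap_jr_j^{-1}U$ is nonempty. Take a nonzero $f\in C_c(U')$ with $0\le f\le1$, and put $c=\frac12\int f\,d\mu$. Lemma~\ref{equi:lemma} gives a measure with the required property for $U'$, but supported on $\Qe^\times L$. If $g\in q_jL$ and $g\chi\in U'$, then $r_jg\in L$ and $r_jg\chi\in U$. So we may push this measure forward by the map sending $g\in q_jL$ to $r_jg$.

(2) Let $\nu$ be such a measure, and apply (1) to a relatively compact $U$. Integration gives $c\,\nu(C)\le\nu(U)$ for every compact $C$, so $\nu$ is finite. The measure $\bar\nu=\sum_jq_j\nu$ is invariant under $\Qe^\times L$. Integrate the inequality of Lemma~\ref{equi:lemma} over compact sets carrying almost all of $\bar\nu$. This shows that $\bar\nu=\bar\nu(X)\mu$. Thus $\nu$ is absolutely continuous with respect to $\mu$, and its density is constant by ergodicity.

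(3) The fixed point set of $g$ in $\hat V$ is the annihilator of the nonzero subspace $(g-1)V$. This is a closed subgroup of infinite index.

(4) For $s\in S\setminus\{1\}$ we have $(s-1)V=V$, which gives freeness. By (\ref{Folner:eq}), the uniform measures on $J_k^{-1}\chi$ converge to the Haar measure of $Y=W_\chi^\perp$. So $\Qe^\times\chi$ is dense in $Y$, and $Y=\bigcup_jq_j\overline{S\chi}$. Hence the closed $S$-invariant set $\overline{S\chi}$ has positive measure in $Y$. By ergodicity it equals $Y$. As $Y$ is infinite and connected, it has no isolated points, and the assertion follows.
\end{proof}

A {\it wall} is a set $\{\chi:\chi(v)=z\}$, where $v\ne0$ and $z\in\Te$ has infinite order. Walls are compact subsets of $X$, and $L$ permutes them. A wall meets each $S$-orbit at most once. Indeed, if it contained both $\chi$ and $s\chi$ with $s\ne1$, then $\chi$ would be trivial on a nonzero rational multiple of $v$, and $z$ would be a root of unity.

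Call a compact set {\it thin} if it is contained in a finite union of walls. Let $\cB$ be the collection of relatively compact subsets of $X$ with thin boundary. It is $L$-invariant and closed under finite unions, intersections and differences. It contains a base for the topology, given by finitely many conditions that $\chi(v)$ lie in an open arc with endpoints of infinite order.

We shall use two consequences. First, let a subset of a member of $\cB$ be specified by a rule which consults the truth of only finitely many statements $g\chi\in B$, with $g\in L$ and $B\in\cB$. Then this subset belongs to $\cB$. Second, for a finite set $F\subseteq S$, call $P\subseteq X$ {\it $F$-separated} if the sets $F\chi$, $\chi\in P$, are pairwise disjoint. By freeness and compactness, every member of $\cB$ has a finite partition into $F$-separated members of $\cB$.

\begin{lemma} \label{thin:lemma}
If $Z$ is thin and $U\subseteq X$ is open and nonempty, then $Z\prec U$.
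\end{lemma}
\begin{proof}
By minimality, $Z$ is a finite union of compact sets $Z_i$, each contained in a wall, such that $g_iZ_i\subseteq U$ for some $g_i\in L$. Suppose that $Z_1,\dots,Z_{i-1}$ have been covered by finitely many compact subsets having pairwise disjoint translates in $U$. The union $Y$ of these translates is thin, so it meets each $S$-orbit in a finite set. By Lemma~\ref{dyn:lemma}(4), each $\chi\in g_iZ_i$ is moved into $U\setminus Y$ by some element of $S$. Hence $g_iZ_i$ is a union of compact sets $Z'_s$, indexed by finitely many distinct $s\in S$, with $sZ'_s\subseteq U\setminus Y$. The sets $sZ'_s$ are pairwise disjoint, because $g_iZ_i$ meets each $S$-orbit at most once and $S$ acts freely.

By induction, $Z$ is covered by finitely many compact sets with pairwise disjoint translates in $U$. Small open neighborhoods of these sets witness $Z\prec U$.
\end{proof}

\begin{lemma} \label{match:lemma}
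Let $A_1,\dots,A_n,B\in\cB$, and let $F\subseteq S$ be a finite symmetric set containing $1$. Suppose that
\[
\Big|B\cap F\Big(\bigcup_iE_i\Big)\Big|\ge2\sum_i|E_i|
\]
for all finite sets $E_i\subseteq A_i$. Then each $A_i$ can be partitioned into sets $A_{i,s}\in\cB$, $s\in F$, so that the sets $sA_{i,s}$ are pairwise disjoint subsets of $B$.
\end{lemma}
\begin{proof}
Form the bipartite graph whose sources are the pairs $(\chi,i)$ with $\chi\in A_i$, whose targets are the points of $B$, and in which $(\chi,i)$ is joined to the points of $B\cap F\chi$. Since $S$ is abelian, $|F^k|$ grows polynomially. Choose $R$ with $2^R>n|F^{2R}|$.

Consider any partial matching and an unmatched source $(\chi,i)$. Let $E^{(0)}=\{(\chi,i)\}$. As long as all neighbors of $E^{(k)}$ are matched, let $E^{(k+1)}$ be the set of their partners. Then $|E^{(k)}|\ge2^k$, while $E^{(k)}\subseteq F^{2k}\chi\times\{1,\dots,n\}$. So for some $k<R$ the set $E^{(k)}$ has an unmatched neighbor. Hence there is an alternating path from $(\chi,i)$ to an unmatched target, all of whose vertices lie over $F^{2R}\chi$. Switching the matching along this path matches $(\chi,i)$, and every source which was matched remains matched.

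Partition the sources into finitely many classes $P\times\{i\}$, with $P\in\cB$ being $F^{2R}$-separated. Start with the empty matching and treat the classes in turn. For each unmatched source in the current class, choose the first path as above, in a fixed ordering of the finitely many possible paths written relative to $\chi$. These paths are pairwise disjoint, so we may switch along all of them at once. Each step consults only finitely many statements $s\chi\in B'$ with $B'\in\cB$. Thus the sets
\[
A_{i,s}=\{\chi:(\chi,i)\mbox{ is matched to }s\chi\}
\]
remain in $\cB$. After the last class, every source is matched.
\end{proof}

The group $L$ may have exponential growth, so Lemma~\ref{match:lemma} cannot be applied to it directly. We first construct a fractional matching using $L$, and then round it along the orbits of $S$.

\begin{proof}[Proof of Proposition~\ref{comp:prop}]
Choose pairwise disjoint nonempty open sets $U_1,U_2,U_3\subseteq U$ with $U_1\in\cB$. Let $c$ be given by Lemma~\ref{dyn:lemma}(1) for $U_1$, and put $\delta=c/4$. Given $C$ with $\mu(C)<\delta$, choose $B\in\cB$ with $C\subseteq B$ and $\mu(\overline B)<\delta$.

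{\it Step 1: a fractional matching.} By Lemma~\ref{dyn:lemma}(2), every invariant probability measure on $\hat V$ gives $\overline B$ mass at most $\mu(\overline B)$. Hence there is a finitely supported probability measure $p_1$ on $L$ with $\sum_gp_1(g)1_B(g^{-1}\xi)\le\delta$ for all $\xi\in X$. Otherwise a limit of averages over F\o lner sets would be an invariant probability measure giving $\overline B$ mass at least $\delta$.

Let $p_2$ be given by Lemma~\ref{dyn:lemma}(1) for $U_1$ and the compact set $\supp(p_1)\overline B$. Let $p$ be the distribution of $g_2g_1$, where $g_1,g_2$ are independent with distributions $p_1,p_2$. Then
\begin{equation} \label{frac:eq}
\sum_gp(g)1_{U_1}(g\chi)\ge c\quad(\chi\in B),\qquad
\sum_gp(g)1_B(g^{-1}\xi)\le\frac c4\quad(\xi\in X).
\end{equation}
Put $D=\supp(p)$. Partition $B$ into finitely many sets $B_\alpha\in\cB$ on each of which the set $\{g\in D:g\chi\in U_1\}$ takes a constant value $D_\alpha$. By (\ref{frac:eq}), $p(D_\alpha)\ge c$.

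{\it Step 2: clusters.} By Lemma~\ref{thin:lemma} there is an open set $N\in\cB$ which contains the boundaries of all the $B_\alpha$ and satisfies $\overline N\prec U_2$. Put $A=B\setminus N$. The closure of $A\cap B_\alpha$ is a compact subset of the interior of $B_\alpha$. Fix an integer $b\ge1/\min_{g\in D}p(g)$. By Lemma~\ref{dyn:lemma}(4) and compactness, there is a finite symmetric set $F\subseteq S$ containing $1$ such that
\[
|F\chi\cap B_\alpha|\ge b\qquad\mbox{for all $\alpha$ and all }\chi\in A\cap B_\alpha.
\]
Choose a maximal $F$-separated subset $M_\alpha$ of $A\cap B_\alpha$. We can take $M_\alpha\in\cB$, by partitioning $A\cap B_\alpha$ into $F$-separated members of $\cB$ and choosing greedily from each in turn. By maximality, $A\cap B_\alpha\subseteq F^2M_\alpha$.

For $\eta\in M_\alpha$ we form a {\it cluster} $Q_\eta$, starting with $F\eta\cap B_\alpha$. Each point $\chi\in A\cap B_\alpha$ not yet covered is added to $Q_{s\chi}$, where $s$ is the first element of $F^2$, in a fixed ordering, with $s\chi\in M_\alpha$. The clusters are pairwise disjoint and cover $A$. They satisfy $Q_\eta\subseteq F^2\eta\cap B_\alpha$ and $|Q_\eta|\ge b$.

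{\it Step 3: rounding.} Since $p(D_\alpha)\ge c$, we can label the points $\chi$ of $Q_\eta$ by elements $\gamma(\chi)\in D_\alpha$ so that each $g\in D_\alpha$ is used at most
\[
\lceil|Q_\eta|\,p(g)/c\rceil\le2|Q_\eta|\,p(g)/c
\]
times. The inequality holds because $|Q_\eta|\,p(g)/c\ge1$. We do this by a rule depending only on $\alpha$ and on the set $\{s\in F^2:s\eta\in Q_\eta\}$. Then the sets $A_g=\{\chi\in A:\gamma(\chi)=g\}$ belong to $\cB$.

Let each $\chi\in A$ spread a unit mass evenly over $\gamma(\chi)Q$, where $Q$ is its cluster. Since $S$ is central, $\gamma(\chi)Q\subseteq U_1\cap F^4\gamma(\chi)\chi$. A point $\xi$ receives mass from points labelled $g$ only if $g^{-1}\xi$ lies in a cluster, hence in $B$, and it then receives at most $2p(g)/c$ from them. By (\ref{frac:eq}), $\xi$ receives at most $1/2$ in all. Therefore the sets $gA_g$ $(g\in D)$, the target set $U_1$, and the set $F^4$ satisfy the hypothesis of Lemma~\ref{match:lemma}.

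It follows that $A$ has a finite partition into sets $P_i\in\cB$ with pairwise disjoint $L$-translates in $U_1$. The union $Z$ of the boundaries of the $P_i$ is thin, so $Z\prec U_3$. Now $C$ is covered by the interiors of the $P_i$, by $\overline N$, and by $Z$. Hence $C\prec U$.
\end{proof}

\section{Isomorphism and Morita equivalence} \label{class:sec}

In this section we identify the ideal in (\ref{ext:eq}) and then the extension itself.

\begin{theorem} \label{ideal:thm}
For every admissible $L$ and every $\sigma$, the algebra $I$ is isomorphic to $\cW$.
\end{theorem}

The algebra $I$ is separable and nuclear. The next three lemmas verify the remaining hypotheses of Theorem~\ref{W:thm}.

\begin{lemma} \label{simple:lemma}
For every nonzero $a\in I_+$ there is a nonzero $h\in C_c(X)_+$ with $h\precsim a$. The algebra $I$ is simple, and every densely defined lower semicontinuous trace on $I$ is a multiple of $\tau$.
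\end{lemma}
\begin{proof}
We may assume that $\|\Phi(a)\|=1$. Choose a finite sum $a'=\sum_{g\in F}f_gu_g$ with $\|a-a'\|<1/4$. By Lemma~\ref{dyn:lemma}(3) there is a point $\chi$ with trivial stabilizer and $\Phi(a)(\chi)>3/4$. Choose $e\in C_c(X)$ with $0\le e\le1$ and $e(\chi)=1$, whose support is disjoint from its translates by $F\setminus\{1\}$. Then $ea'e=e\Phi(a')e$, so $\|eae-e\Phi(a)e\|<1/2$. Thus $h=(e\Phi(a)e-1/2)_+$ is nonzero and $h\precsim a$. Simplicity now follows from minimality.

A trace $\rho$ as in the statement is finite on the Pedersen ideal, which contains $C_c(X)$. By Lemma~\ref{dyn:lemma}(2), its restriction to $C_c(X)$ is $\lambda\mu$ for some $\lambda\ge0$. Let $g\ne1$ and $f\in C_c(X)$. If the support of $f$ misses the fixed point set of $g$, a partition of unity gives $\rho(fu_g)=0$. In general $|\rho(fu_g)|\le\lambda\int|f|\,d\mu$, and the fixed point set is closed and null. So $\rho(fu_g)=0$ for every $f$. It follows that $\rho(eae)=\lambda\tau(eae)$ for $e\in C_c(X)_+$ and $a\in I$. Letting $e$ run through an approximate unit, we obtain $\rho=\lambda\tau$.
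\end{proof}

\begin{lemma} \label{K:lemma}
The algebras $I$ and $C^*(L;\sigma)$ satisfy the UCT, and $K_*(I)=0$.
\end{lemma}
\begin{proof}
Let $\cK$ be the algebra of compact operators. By \cite{PR}, $I\otimes\cK$ is an ordinary crossed product of $C_0(X)\otimes\cK$ by $L$, for an action inducing the given action on $K$-theory. Likewise $C^*(L;\sigma)\otimes\cK$ is a crossed product of $\cK$ by $L$. The group $L$ is torsion-free and amenable. By the Higson--Kasparov theorem \cite{HK}, crossed products by $L$ therefore preserve the UCT \cite{MN}, and there is a spectral sequence \cite{Kasparov}
\[
E^2_{ij}=H_i(L;K_j(C_0(X)))\Longrightarrow K_{i+j}(I).
\]
Since $\hat V$ is an inverse limit of tori, $K_*(C(\hat V))$ is naturally the exterior algebra of the abelian group $V$. So $K_*(C_0(X))=\bigoplus_{k\ge1}\bigwedge^kV$, and the $E^2$ term vanishes by Lemma~\ref{homology:lemma}.
\end{proof}

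The construction in the next proof is modelled on \cite[Section 12]{Kerr}.

\begin{lemma} \label{Z:lemma}
The algebra $I$ is $\cZ$-stable.
\end{lemma}
\begin{proof}
We apply Theorem~\ref{tracial:thm}. Fix $n$, $\eps$, $x$ and $a$ as there. For the commutator condition it suffices to treat a finite set $\cF\subseteq C_0(X)$ together with the unitaries $u_g$, for $g$ in a finite symmetric set $F\subseteq L$ containing $1$. Take $h\precsim a$ as in Lemma~\ref{simple:lemma}. Let $\delta$ be given by Proposition~\ref{comp:prop} for $U=\{h>0\}$, and fix an integer $R>1/\eps$.

The action on $(X,\mu)$ is essentially free. By the Ornstein--Weiss Rokhlin lemma \cite{OW}, there are finitely many Borel sets $P_j\subseteq X$ and finite sets $Q_j\subseteq L$ with the following properties. The sets $qP_j$ $(q\in Q_j)$ are pairwise disjoint, and those with $F^Rq\subseteq Q_j$ have total measure greater than $1-\delta$. Subdividing the $P_j$, we may assume that each $f\in\cF$ varies by less than $\eps/n^2$ on each $qP_j$.

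Split each $P_j$ into $n$ sets of equal measure. By ergodicity these are equidecomposable under $L$, modulo null sets, using countably many pieces. Keep finitely many of the pieces and shrink them to compact sets, losing very little measure. After reindexing we have finitely many compact sets $Y_l$, elements $t_{l,1},\dots,t_{l,n}\in L$, and finite sets $Q_l\subseteq L$ such that
\begin{enumerate}
\item[(i)] the sets $qt_{l,i}Y_l$, for all $l$, all $q\in Q_l$ and $1\le i\le n$, are pairwise disjoint;
\item[(ii)] $|f(qt_{l,i}y)-f(qt_{l,j}y)|<\eps/n^2$ for $f\in\cF$, $q\in Q_l$, $y\in Y_l$ and all $i,j$;
\item[(iii)] the sets in (i) with $F^Rq\subseteq Q_l$ have total measure greater than $1-\delta$.
\end{enumerate}
Choose open sets $O_l\supseteq Y_l$ for which (i) and (ii) still hold. Choose $k_l\in C_c(O_l)$ with $0\le k_l\le1$ and $k_l=1$ on a neighborhood of $Y_l$.

For $q\in L$, let $d_l(q)$ be the least $m\ge0$ with $F^mq\not\subseteq Q_l$, or $\infty$ if there is none. Put
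\[
w_l(q)=\min\{1,\max\{0,d_l(q)-1\}/R\}.
\]
Then $w_l(q)=1$ if $F^Rq\subseteq Q_l$, and $w_l(q)=0$ unless $Fq\subseteq Q_l$. Moreover $|w_l(gq)-w_l(q)|\le1/R$ for $g\in F$.

Let $e_{ij}$ be the matrix units of $M_n$. By (i), the formulas
\[
\pi_{l,q}(k\otimes e_{ij})=u_qu_{t_{l,i}}\,k\,u_{t_{l,j}}^*u_q^*\qquad(q\in Q_l)
\]
define $*$-homomorphisms $C_0(O_l)\otimes M_n\to I$ with pairwise orthogonal ranges. Hence
\[
\varphi(z)=\sum_l\sum_{q\in Q_l}w_l(q)\,\pi_{l,q}(k_l\otimes z)
\]
is a completely positive contractive order zero map.

Let $z\in M_n$ be a contraction. By (ii), $\|[\varphi(z),f]\|<\eps$ for $f\in\cF$. The cocycle cancels under conjugation, so for $g\in F$ we have
\[
u_g\varphi(z)u_g^*-\varphi(z)=\sum_l\sum_{q\in Q_l}\big(w_l(g^{-1}q)-w_l(q)\big)\pi_{l,q}(k_l\otimes z).
\]
This has norm at most $1/R<\eps$.

Finally, $\varphi(1)\in C_c(X)$, and by (iii) it equals $1$ on an open set $O$ with $\mu(O)>1-\delta$. Choose $e\in C_c(X)$ with $0\le e\le1$ and $\|ex-x\|<\eps/2$. Put $f_0=e^2(1-\varphi(1))$. Then
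\[
(x(1-\varphi(1))x-\eps)_+\precsim xf_0x\precsim f_0 .
\]
The function $f_0$ is supported in the compact set $C=\supp(e)\setminus O$, and $\mu(C)<\delta$. So $C\prec U$. Using a partition of unity, write $f_0=\sum_if_i$ with $f_i\ge0$, where the translates $u_{g_i}f_iu_{g_i}^*$ have pairwise disjoint supports in $U$. Then
\[
f_0\precsim\bigoplus_if_i\precsim\sum_iu_{g_i}f_iu_{g_i}^*\precsim h\precsim a. \qedhere
\]
\end{proof}

Theorem~\ref{ideal:thm} follows from these lemmas and Theorem~\ref{W:thm}. The next proposition is a special case of the classification of extensions in \cite{LN, GLN}. We derive the form that we need.

\begin{proposition} \label{ext:prop}
For $j=1,2$, let $0\to\cW\to E_j\to A_j\to0$ be an essential extension with $E_j$ unital, split by a unital $*$-homomorphism $\iota_j$. Suppose that $A_j$ is separable and nuclear and satisfies the UCT. Regard $E_j$ as a subalgebra of $M(\cW)$, and let $\bar\tau$ be the extension to $M(\cW)$ of the tracial state of $\cW$. If $\alpha:A_1\to A_2$ is an isomorphism such that $\bar\tau\iota_1$ and $\bar\tau\iota_2\alpha$ agree on $K_0(A_1)$, then $E_1\cong E_2$.
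\end{proposition}
\begin{proof}
Let $\pi:M(\cW)\to D=M(\cW)/\cW$ be the quotient map. The maps $\beta_1=\pi\iota_1$ and $\beta_2=\pi\iota_2\alpha$ are unital and injective, and $E_j=\pi^{-1}(\beta_j(A_1))$. Since $K_*(\cW)=0$, Theorem~\ref{corona:thm} gives $K_0(D)\cong\Re$ and $K_1(D)=0$, and shows that $\beta_1$ and $\beta_2$ agree on $K$-theory. These groups are divisible, so the UCT shows that $\beta_1$ and $\beta_2$ have the same $KK$-class. By Theorem~\ref{Kirchberg:thm} there are unitaries $w_n\in D$ with
\[
\|w_{n+1}-w_n\|\to0,\qquad w_n\beta_1(a)w_n^*\to\beta_2(a)\quad(a\in A_1).
\]

We assemble them into one unitary. Lift $w_n$ to a contraction $x_n\in M(\cW)$. For a dense sequence $(a_k)$ in $A_1$, put $y_k=\iota_1(a_k)$ and $y'_k=\iota_2\alpha(a_k)$. Take a quasicentral approximate unit $(e_n)$ of $\cW$ with $e_{n+1}e_n=e_n$. After passing to a subsequence of it, the elements $f_n=(e_{n+1}-e_n)^{1/2}$ satisfy
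\[
\|[f_n,y]\|<2^{-n},\qquad\|f_ny\|<\|\pi(y)\|+2^{-n}
\]
whenever $y$ is one of $x_k$, $y_k$, $y'_k$, $x_k^*x_l-1$, $x_kx_l^*-1$, $x_ny_k-y'_kx_n$ with $k,l\le n+1$. The series $x=\sum_nf_nx_nf_n$ converges strictly. We have $f_nf_m=0$ for $|n-m|>1$ and $\sum_nf_n^2=1-e_1$. So, modulo $\cW$,
\begin{align*}
xy_k-y'_kx&\equiv\sum_nf_n(x_ny_k-y'_kx_n)f_n,\\
x^*x-1&\equiv\sum_{|n-m|\le1}f_n^2(x_n^*x_m-1)f_m^2,
\end{align*}
and similarly for $xx^*-1$. In each sum the terms tend to $0$, and terms with distant indices are orthogonal. Hence the sums lie in $\cW$. Thus $w=\pi(x)$ is a unitary with $w\beta_1(a)w^*=\beta_2(a)$ for all $a$.

Since $D$ is simple and purely infinite with $K_1(D)=0$, its unitary group is connected \cite{Cuntz}. So $w$ lifts to a unitary in $M(\cW)$, and this unitary conjugates $E_1$ onto $E_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class:thm}]
Write $E_j=C^*(G_j;\sigma_j)$, with ideal $I_j\cong\cW$ and canonical trace $\tau_j$. A tracial state of $E_j$ which has norm $1$ on $I_j$ is determined by its restriction to $I_j$. So $\tau_j$ is the only such trace, and it agrees with $\bar\tau$. Along the splitting $A_j\subseteq E_j$, it restricts to the canonical trace of $A_j$.

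The ``if'' part of (1) is now Proposition~\ref{ext:prop}. For the ``if'' part of (2), the equivalence gives an isomorphism $A_2\cong qM_n(A_1)q$ for some full projection $q\in M_n(A_1)$, under which the normalized canonical traces agree on $K_0$. Using the splitting, regard $q$ as a full projection in $M_n(E_1)$. Then $qM_n(E_1)q$ is an essential extension of $qM_n(A_1)q$ by $qM_n(I_1)q$, with a unital splitting. The ideal is a full hereditary subalgebra of $M_n(\cW)$, so it is isomorphic to $\cW$ by Theorem~\ref{W:thm}. Proposition~\ref{ext:prop} gives $qM_n(E_1)q\cong E_2$.

For the ``only if'' parts, suppose that $E_2\cong qM_n(E_1)q$ with $q$ a full projection in $M_n(E_1)$. In case (1) we take $n=1$ and $q=1$. Being simple and essential, $I_j$ is the smallest nonzero ideal of $E_j$. So the isomorphism carries $I_2$ onto $qM_n(I_1)q$ and passes to the quotients. By the first paragraph it carries $\tau_2$ to the normalized restriction of $\tau_1\otimes{\rm Tr}$. Finally, $K_*(I_j)=0$, so the quotient map gives an isomorphism $K_0(E_j)\cong K_0(A_j)$ whose inverse is induced by the splitting. This isomorphism identifies $(\tau_j)_*$ with $\omega_j$, and the assertions follow.
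\end{proof}

\section{Metabelian groups and finitely generated groups} \label{groups:sec}

We shall distinguish the groups by means of the following observation.

\begin{lemma} \label{distinct:lemma}
Suppose that $L_j\subseteq\GL(V_j)$, $j=1,2$, has a finite normal series with free abelian factors. If $V_1\rtimes L_1\cong V_2\rtimes L_2$, then some linear isomorphism $V_1\to V_2$ conjugates $L_1$ onto $L_2$. In particular $L_1\cap\Qe^\times=L_2\cap\Qe^\times$.
\end{lemma}
\begin{proof}
Descending the series, we see that only the identity of $L_j$ has roots of all orders. So $V_j$ is exactly the set of elements of $V_j\rtimes L_j$ having roots of all orders. A group isomorphism therefore restricts to an additive, hence $\Qe$-linear, bijection $V_1\to V_2$. It conjugates $L_1$ onto $L_2$, since $L_j$ is the group of automorphisms of $V_j$ induced by conjugation.
\end{proof}

\begin{lemma} \label{field:lemma}
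Let $K$ be a countable field of characteristic $0$, and let $L$ be a torsion-free subgroup of finite index in $K^\times$. Then $L\subseteq\GL(K)$ is admissible.
\end{lemma}
\begin{proof}
Only (A2) needs proof, and we may assume that $F$ is nonempty and $V_0\ne0$. Let $r_1,\dots,r_m$ represent the cosets of $L$, and put $V_1=\sum_j\sum_{v\in F}r_jv^{-1}V_0$. Let $d=\dim V_1$. Choose an infinite sequence in $V_1$ any $d$ terms of which span $V_1$. Infinitely many terms lie in a single coset $r_jL$. Dividing these by $r_j$, we obtain $g_1,g_2,\ldots\in L$ such that, for each $v\in F$, any $d$ of the vectors $g_iv$ span $r_j^{-1}vV_1\supseteq V_0$. A subspace not containing $V_0$ therefore contains fewer than $d$ of them. Take $p=\frac1N\sum_{i\le N}\delta_{g_i}$ with $N>d/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}(2)]
The multiplicative group of a finitely generated field of characteristic $0$ is the product of a finite group and a free abelian group of countably infinite rank. So subgroups $L$ as in the statement exist, and each is free abelian of countably infinite rank. An isomorphism between two of them induces a trace-preserving isomorphism of their $C^*$-algebras. The first assertion thus follows from Lemma~\ref{field:lemma} and Theorem~\ref{class:thm}.

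By (A2), $L$ spans $K$ over $\Qe$. So the span of $L$ in ${\rm End}_\Qe(K)$ is a copy of the field $K$. The second assertion follows from Lemma~\ref{distinct:lemma}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tori:coro}]
All tracial states of a noncommutative torus agree on $K_0$ \cite[Lemma 2.3]{Elliott}. The same then holds for $C^*(L_j;\sigma_j|_{L_j})$, which is an inductive limit of noncommutative tori. So the conditions on $\omega_j$ in Theorem~\ref{class:thm} hold automatically. This proves the first assertion.

In the situation of the second assertion, the surjection factors through $L_j$, and $C^*(L_j;\sigma_j|_{L_j})\cong A_{\theta_j}\otimes C(\Te^\infty)$. By \cite[Theorem 3.1]{EL}, $A_{\theta_j}$ is strongly Morita equivalent to $B_j\otimes C(\Te^{k_j})$ for some $k_j\ge0$, where $B_j$ is a simple noncommutative torus or $\Ce$. The simple quotients of $A_{\theta_j}$ are then strongly Morita equivalent to $B_j$. The algebras $B_j\otimes C(\Te^\infty)$ are strongly Morita equivalent exactly when the $B_j$ are. By \cite[Theorem 1.1]{EL}, this happens exactly when the $B_j$ have isomorphic ordered $K_0$-groups.
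\end{proof}

We turn to finitely generated groups. The device of producing all the primes from one diagonal automorphism and a shift goes back to Hall \cite{Hall}.

Enumerate the primes as $(\ell_j)_{j\in\Ze}$. Fix $\kappa\in\{\pm1\}^\Ze$, and put $r_j=\kappa_j\ell_j$. The $r_j$ freely generate a subgroup $S_\kappa$ of index $2$ in $\Qe^\times$. In the field $\Qe(x_j:j\in\Ze)$ of rational functions, let $T_\kappa$ be the multiplicative group generated by
\begin{equation} \label{basis:eq}
r_j,\qquad x_j,\qquad 1+sx_j\qquad(j\in\Ze,\ s\in S_\kappa).
\end{equation}
By unique factorization, these elements form a basis of the free abelian group $T_\kappa$. Let $V_\kappa$ be the $\Qe$-span of $T_\kappa$. It is the ring obtained from $\Qe[x_j:j\in\Ze]$ by inverting the elements (\ref{basis:eq}).

Define field automorphisms $t$ and $a$ by
\[
t(x_j)=x_{j+1},\qquad a(x_j)=r_jx_j.
\]
They preserve $T_\kappa$ and $V_\kappa$. The automorphisms $a_i=t^iat^{-i}$ satisfy $a_i(x_j)=r_{j-i}x_j$, so they form a basis of a free abelian group $H$. Thus $\Delta=\langle a,t\rangle=H\rtimes\langle t\rangle$ is the wreath product $\Ze\wr\Ze$. The group
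\[
L_\kappa=T_\kappa\rtimes\Delta
\]
acts faithfully and linearly on $V_\kappa$, with $T_\kappa$ acting by multiplication. It has a normal series with free abelian factors $T_\kappa$, $H$, $\Ze$. Its group of scalars is $T_\kappa\cap\Qe^\times=S_\kappa$. Put $G_\kappa=V_\kappa\rtimes L_\kappa$.

\begin{lemma} \label{fg:lemma}
The group $L_\kappa\subseteq\GL(V_\kappa)$ is admissible.
\end{lemma}
\begin{proof}
Again only (A2) needs proof. Let $F$, $V_0$ and $\eps$ be given. Choose a finite set $J\subseteq\Ze$, of cardinality $n\ge1$, such that $F$ and $V_0$ lie in the ring $R$ obtained from $\Qe[x_j:j\in J]$ by inverting the elements (\ref{basis:eq}) with $j\in J$. Each $v\in F$ is a unit of $R$ times a nonzero polynomial $f_v$.

The group $H$ preserves $R$ and acts by translations on the torus $(\Ce^\times)^J$. Its image in this torus is Zariski dense, because the $r_j$ are multiplicatively independent. Fix $N>2n/\eps$. We choose $h_1,\dots,h_N\in H$ so that, for each $v\in F$ and $k\le n+1$, any $k$ of the polynomials $h_i(f_v)$ have a common zero set of dimension at most $n-k$ in the torus. This is done by induction. Pick a point on each irreducible component of each of the finitely many zero sets already obtained. By Zariski density, the next $h_i$ can be chosen so that no $h_i(f_v)$ vanishes at any of these points.

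In particular, any $n+1$ of the $h_i(f_v)$ have no common zero in the torus. By the Nullstellensatz, any $n+1$ of the elements $h_i(v)$ generate the unit ideal of $R$. Hence there is a finite-dimensional subspace $V_1\subseteq R$ such that
\begin{equation} \label{span:eq}
V_0\subseteq\sum_{i\in\Sigma}V_1h_i(v)\qquad\mbox{for all }v\in F\mbox{ and all }\Sigma\mbox{ with }|\Sigma|=n+1.
\end{equation}
Choose $y\in T_\kappa$ and $d\ge1$ such that $yV_1$ consists of polynomials in the $x_j$, $j\in J$, of degree at most $d$ in each variable. For $s=(s_{jl})\in\Qe^{nd}$ put
\[
m(s)=y^{-1}\prod_{j\in J}\prod_{l=1}^d(1+s_{jl}x_j).
\]
This is a polynomial of degree $nd$ in $s$, whose coefficients span a space containing $V_1$. It takes values in $T_\kappa$ when all $s_{jl}\in S_\kappa$. Choose a finite set $\Gamma\subseteq S_\kappa$ with $|\Gamma|>2nd/\eps$. Let $p$ be the distribution of $m(s)h_i\in L_\kappa$, where $(s,i)$ is uniform on $\Gamma^{nd}\times\{1,\dots,N\}$.

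Let $v\in F$, and let $W$ be a subspace not containing $V_0$. By (\ref{span:eq}), we have $V_1h_i(v)\subseteq W$ for at most $n$ values of $i$. For every other $i$, the polynomial map $s\mapsto m(s)h_i(v)+W$ into $V_\kappa/W$ is nonzero. By the Schwartz--Zippel bound it vanishes on a proportion at most $nd/|\Gamma|$ of the grid $\Gamma^{nd}$. Therefore
\[
p(\{g:gv\in W\})\le\frac nN+\frac{nd}{|\Gamma|}<\eps. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}(1)]
The group $G_\kappa$ is torsion-free and solvable, of derived length at most $4$. We claim that it is generated by the five elements $a,\,t,\,x_0,\,1+x_0\in L_\kappa$ and $1\in V_\kappa$. The subgroup which they generate contains $\Delta$. It therefore contains every $x_j$, every $r_{-i}=a_i(x_0)x_0^{-1}$, and every $1+sx_j$. So it contains $L_\kappa$. It then contains the additive group generated by $T_\kappa\subseteq V_\kappa$. This is all of $V_\kappa$, since $S_\kappa$ generates $\Qe$ additively.

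Let $\kappa'$ be another choice of signs. Let $s\mapsto s'$ be the isomorphism $S_\kappa\to S_{\kappa'}$ sending $\kappa_j\ell_j$ to $\kappa'_j\ell_j$. The assignment
\[
s\mapsto s',\qquad x_j\mapsto x_j,\qquad 1+sx_j\mapsto1+s'x_j
\]
matches the bases (\ref{basis:eq}). So it defines an isomorphism $T_\kappa\to T_{\kappa'}$, which intertwines the two actions of $\Ze\wr\Ze$. Hence $L_\kappa\cong L_{\kappa'}$. By Lemma~\ref{fg:lemma} and Theorem~\ref{class:thm}, $C^*(G_\kappa)\cong C^*(G_{\kappa'})$.

On the other hand, $S_\kappa\ne S_{\kappa'}$ when $\kappa\ne\kappa'$. By Lemma~\ref{distinct:lemma}, the groups $G_\kappa$ are pairwise nonisomorphic.
\end{proof}

\begin{remark}
The isomorphisms in Theorem~\ref{main:thm} have no algebraic counterpart. All the groups in that theorem are left-orderable, being iterated extensions of torsion-free abelian groups. So their complex group rings have only trivial units, and these rings determine the groups. The examples also show that bi-orderability is not a $C^*$-algebraic invariant. Indeed $\Qe\rtimes\Qe_{>0}$ is bi-orderable, while $\Qe\rtimes L$ is not as soon as $L$ contains a negative number.
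\end{remark}

\begin{remark}
Our groups contain a nontrivial divisible subgroup, so they are not residually finite. The method does not decide whether torsion-free polycyclic groups, or finitely generated torsion-free nilpotent groups of class at least $3$, are $C^*$-superrigid.
\end{remark}

\end{document}
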